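# Non-intersecting squared Bessel paths with arbitrary starting and ending points: the hard-edge tacnode as a reweighted Airy line ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ non-intersecting squared Bessel paths with parameter $\alpha>-1$, whose starting points and ending points are both arbitrary configurations in a compact subset of $(0,\infty)$. The paths are tangent to the hard edge when a certain mixed moment of the Harish-Chandra–Itzykson–Zuber measure equals one. In this critical regime we prove that they converge, as continuous curves, to a limit that depends only on $\alpha$ and one real parameter. At each fixed time the limit has Delvaux's hard-edge tacnode kernel. We identify it with the Airy line ensemble reweighted by a renormalized inverse-square energy. The normalizing constant of this weight gives the double scaling limit of the rectangular spherical integral with two arbitrary sources.

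## 1. Introduction

Two groups of non-intersecting paths that touch at one point are described near that point by the tacnode process [AFvM, DKZ, Jo2]. Delvaux [De] found its counterpart at a hard edge. He let $n$ non-intersecting squared Bessel paths start at one point and end at one point, tuned so that their hull is tangent to the origin. At each fixed time he obtained a limiting kernel, built from a $4\times4$ Riemann–Hilbert problem for the inhomogeneous Painlevé II equation.

Delvaux and Vető [DV] found a multi-time kernel for the same model when $\alpha$ is a non-negative integer. Ferrari and Vető [FV] and Liechty and Wang [LW] treated Brownian paths near a wall, which correspond to $\alpha=\pm1/2$. Large gap asymptotics are given in [LYZ]. All of these works concern paths with a common starting point and a common ending point. Liechty and Wang remark that the available results did not yet justify calling the process universal [LW, Sec. 1.4.2].

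The obstacle is that the size of the Riemann–Hilbert problem grows with the number of distinct endpoints. When both sets of endpoints are general, no usable formula for the kernel is known. For Brownian bridges, Huang [Hu] obtained Airy statistics at a fixed time under regularity assumptions on the endpoints. For Bessel bridges with integer $\alpha$ the partition function is a rectangular spherical integral, whose exponential growth rate was found by Guionnet and Huang [GH].

In this paper we prove that the hard-edge tacnode is universal for arbitrary starting *and* ending points and for every $\alpha>-1$. We assume no regularity of the endpoints, and their empirical measures need not converge. We also show that the whole family of limits comes from the Airy line ensemble by an explicit change of measure.

Exponential functionals of the Airy line ensemble were recently used by Quastel and Rodriguez [QR] to represent solutions of the KP equation. The functional that we need has a singular potential and diverges logarithmically. For $|\alpha|<1/2$ it also enters with the attractive sign.

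We now describe the model. It is convenient to work with the square roots of the paths. Put
$$
p_t(x,y)=\sqrt{\frac{n}{2\pi t}}\,e^{-\frac{n(x-y)^2}{2t}},\qquad
p^\alpha_t(x,y)=\frac{n\sqrt{xy}}{t}\,e^{-\frac{n(x^2+y^2)}{2t}}I_\alpha\Big(\frac{nxy}{t}\Big).
$$
The first is the Brownian transition density with variance $1/n$. The second is the Bessel transition density, up to a conjugation that does not affect bridges.

Let $a_1\le\dots\le a_n$ and $b_1\le\dots\le b_n$ be positive numbers, which may depend on $n$. We write $P$ for the law of $n$ Bessel bridges $X_1<\dots<X_n$ on $[0,1]$, from $a_i$ to $b_i$, conditioned not to intersect. Thus the $X_i^2$ are non-intersecting squared Bessel paths. For $\alpha<0$ the origin is reflecting. We write $Q$ for the law of non-intersecting Brownian bridges with the same endpoints and no wall. Repeated endpoints are defined by continuity. Throughout,
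$$
g=\tfrac12\big(\alpha^2-\tfrac14\big),\qquad \operatorname{tr}=\tfrac1n\operatorname{Tr}.
$$

## 2. Statement of results

### 2.1 A reweighted Airy line ensemble

Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble [CH]. For $\sigma\in\mathbb R$ let $\mathbf Q^\sigma$ be the law of
$$
\xi_i(s)=\sigma+s^2-\mathcal A_i(s),\qquad i\ge1,\ s\in\mathbb R.
$$
A *box* is a set $\mathfrak B=\{1,\dots,k\}\times(s_1,s_2)$, possibly empty. Given the values $\xi_i(s)$ outside a box, the curves inside are Brownian bridges of variance $2$, conditioned to avoid each other and $\xi_{k+1}$. This is the Brownian Gibbs property.

Let $Z_{\mathfrak B}$ be the partition function of these $k$ bridges, that is, the product of their transition densities times the probability of avoidance. Let $h_{\mathfrak B}$ be the infimum of $\xi_i(s)$ over $(i,s)\notin\mathfrak B$. If $h_{\mathfrak B}>0$, define $Z^\alpha_{\mathfrak B}$ in the same way from Bessel bridges of variance $2$, and put $\rho_{\mathfrak B}=Z^\alpha_{\mathfrak B}/Z_{\mathfrak B}$. The renormalized energy outside the box is
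$$
\mathcal F_{\mathfrak B}=\lim_{R\to\infty}\bigg[\,2\sum_{i\ge1}\int\Big(\frac{\mathbf 1_{(i,s)\notin\mathfrak B}}{\xi_i(s)^2}-\operatorname{Re}\frac1{(\xi_i(s)-\mathrm iR)^2}\Big)ds-\log R\bigg].\tag{2.1}
$$
We define a measure $\nu_{\mathfrak B}$ in two steps. First weight $\mathbf Q^\sigma$ by $\mathbf 1_{h_{\mathfrak B}>0}\,\rho_{\mathfrak B}\,e^{-g\mathcal F_{\mathfrak B}}$. Then resample the curves in the box as Bessel bridges avoiding each other and $\xi_{k+1}$.

**Theorem 2.1** (Existence). *Let $\alpha>-1$ and $\sigma\in\mathbb R$. The limit (2.1) exists in $\mathbf Q^\sigma$-probability on $\{h_{\mathfrak B}>0\}$. As the box grows, $\nu_{\mathfrak B}$ increases to a measure $\nu$ whose total mass $\mathcal Z_\alpha(\sigma)$ is finite and positive. For $\alpha\ge0$, the probability measure $\mathbf P^{\alpha,\sigma}=\nu/\mathcal Z_\alpha(\sigma)$ is given by*
$$
\frac{d\mathbf P^{\alpha,\sigma}}{d\mathbf Q^\sigma}=\frac{1}{\mathcal Z_\alpha(\sigma)}\,\mathbf 1_{\inf\xi_1>0}\;e^{-g\mathcal F_\emptyset}.\tag{2.2}
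$$

For $\alpha<0$ the lowest curve can touch the origin, and this is why boxes are needed.

### 2.2 Critical asymptotics for arbitrary endpoints

Let $B=\operatorname{diag}(b_j)$ and $A=U\operatorname{diag}(a_j)U^*$. Here the unitary matrix $U$ has the Harish-Chandra–Itzykson–Zuber (HCIZ) law, whose density with respect to Haar measure is proportional to $e^{n\operatorname{Tr}AB}$. Define
$$
m_{jk}=\mathbb E\operatorname{tr}(A^{-j}B^{-k}),\qquad m=m_{12}+m_{21},\qquad t^*=m_{12}/m,
$$
$$
\gamma=\frac{t^{*2}m_{31}-t^*(1-t^*)m_{22}+(1-t^*)^2m_{13}}{m},\qquad \lambda=\gamma^{1/3}n^{-2/3},\qquad\theta=2n\lambda^2 .
$$
We assume that, for some constant $L$,
$$
L^{-1}\le a_i,b_i\le L,\qquad \sigma_n:=\frac{1-m_{11}}{m\lambda}\longrightarrow\sigma\in\mathbb R.\tag{2.3}
$$
The numbers $m$, $t^*$, $1-t^*$ and $\gamma$ are then bounded above and below by positive constants. For $\gamma$ this follows from $m_{22}^2\le m_{31}m_{13}$. The rescaled paths are
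$$
\xi_i(s)=\lambda^{-1}X_i(t^*+\theta s).\tag{2.4}
$$

**Theorem 2.2** (Universality). *Let $\alpha>-1$ and assume (2.3). Under $P$ the paths (2.4) converge in law to $\mathbf P^{\alpha,\sigma}$, in the topology of locally uniform convergence of each curve. Under $\mathbf P^{\alpha,\sigma}$, the points $\xi_i(s)^2$ at a fixed time $s$ form a determinantal process with the kernel*
$$
K^{\rm tacnode}\big(\cdot,\cdot\,;\tfrac12(\sigma+s^2),-s,\alpha\big)
$$
*of [De].*

**Theorem 2.3** (Asymptotics of the partition function). *Under the same assumptions,*
$$
D_n:=\frac{\det\big[\sqrt{2\pi na_ib_j}\,I_\alpha(na_ib_j)\big]_{i,j=1}^n}{\det\big[e^{na_ib_j}\big]_{i,j=1}^n}=(m\lambda)^{g}\,\big(\mathcal Z_\alpha(\sigma)+o(1)\big).
$$
*In terms of the Tracy–Widom distribution functions,*
$$
\mathcal Z_{1/2}(\sigma)=F_{\rm GOE}(2^{2/3}\sigma),\qquad \mathcal Z_0(\sigma)=e^{-\zeta'(-1)+\sigma^3/6}\,F_{\rm GUE}(-2^{1/3}\sigma).
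$$

**Remark 2.4** (The critical regime). Any two configurations in $[L^{-1},L]$ can be made critical by a common bounded dilation, that is, by a choice of temperature. Indeed, $m_{11}$ is continuous in the endpoints and lies between $(a_nb_n)^{-1}$ and $(a_1b_1)^{-1}$. If all $b_j$ equal $b$, the condition $m_{11}=1$ becomes $\frac1n\sum_i(a_ib)^{-1}=1$. This is the transition point of Brézin and Gross [BG].

**Remark 2.5** (Spherical integrals). For integer $\alpha\ge 0$, the number $D_n$ is, up to elementary factors, the ratio of the rectangular spherical integral to the HCIZ integral. In view of [De] we expect a Painlevé II formula for $\mathcal Z_\alpha$ for every $\alpha$. We do not prove this.

### 2.3 About the proof

Away from the origin, $P$ is $Q$ weighted by $\exp(-\frac gn\sum_i\int X_i^{-2}dt)$. Every scale between $n^{-2/3}$ and $1$ contributes equally to this energy, and we must evaluate it up to $o(1)$.

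We do so with a transport equation, along straight lines, for a mixed resolvent of two matrices. Such resolvents are known to encode spectral curves [Mo, BE]. Complex characteristics go back to [Ma], and were used for Dyson Brownian motion in [AdH]. We control the error in the transport equation by forward and backward martingales, an idea of Lyons and Zheng [LZ].

We also use Gibbs resampling as in [CH] and the following theorem, which we state in our normalization.

**Theorem A** (Aggarwal and Huang [AH]). *Let $\xi_1<\xi_2<\cdots$ be random continuous curves on $\mathbb R$ with the Brownian Gibbs property of variance $2$. Suppose that for each $\eta>0$ there is $M$ such that $\mathbb P(|\xi_1(s)-s^2|\le\eta s^2+M)\ge1-\eta$ for all $s$. Then $\xi$ has the law of $s^2-\mathcal A_i(s)+\zeta_0+\zeta_1s$, where the random pair $(\zeta_0,\zeta_1)$ is independent of $\mathcal A$.*

### Outline of the paper

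Section 3 contains comparison estimates and Section 4 derives the transport equation. In Section 5 we estimate the Brownian paths and their energy on all scales, and in Section 6 we find the joint limit. Section 7 passes to the Bessel paths and proves the three theorems.

By continuity we may assume that the endpoints are distinct. We enlarge $L$ so that $|\sigma_n|\le L$, and we take $n$ large. Constants $c,C$, and those implied by $\asymp$, depend only on $L$ and $\alpha$. Primed constants may also depend on a parameter $\varepsilon$ introduced in Section 5.

## 3. Comparison estimates

We use boxes and the ratios $\rho_{\mathfrak B}$ also for the paths $X_i$, with variance $1/n$ and $X_{n+1}=\infty$. These ratios are unchanged by the scaling (2.4). Put
$$
F_{\mathfrak B}=\frac1n\sum_i\int_0^1\frac{\mathbf 1_{(i,t)\notin\mathfrak B}}{X_i(t)^2}\,dt .
$$
On paths that stay positive, the Bessel bridge measure of mass $p^\alpha$ has density $\exp(-\frac gn\int X^{-2}dt)$ with respect to the Brownian bridge measure of mass $p$; see [RY, Ch. XI]. By the Karlin–McGregor formula, $D_n$ is the ratio of the two full partition functions. Hence
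$$
D_n\,\mathbb E_P[\varphi]=\mathbb E_Q\big[\varphi\,\rho_{\mathfrak B}\,e^{-gF_{\mathfrak B}}\big]\tag{3.1}
$$
for every function $\varphi\ge0$ of the paths outside $\mathfrak B$ that vanishes unless those paths are positive.

The next lemma is of a familiar type; compare [CH, Wu].

**Lemma 3.1** (Monotonicity). *(a) Non-intersecting Brownian or Bessel bridges between a floor and a ceiling are stochastically increasing in the endpoints, the floor and the ceiling.*

*(b) Let $\alpha'\ge|\alpha|$. The bridges with parameter $\alpha$ lie stochastically below those with parameter $\alpha'$, and $Z^\alpha_{\mathfrak B}/Z^{\alpha'}_{\mathfrak B}$ is decreasing in the endpoints and the ceiling.*

*Proof.* First impose the constraints only at finitely many times. The joint density is then a product of transition densities and indicators $\mathbf 1_{x<y}$. Each factor is totally positive of order two, so (a) follows from the FKG–Holley inequalities [KR].

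The Wronskian $w(z)=z\,(I_\alpha\,\partial_zI_{\alpha'}-I_{\alpha'}\,\partial_zI_\alpha)$ is non-negative near $0$, and $w'=(\alpha'^2-\alpha^2)I_\alpha I_{\alpha'}/z\ge0$. So $p_t^\alpha/p_t^{\alpha'}$ decreases in both variables. The ratio $Z^\alpha_{\mathfrak B}/Z^{\alpha'}_{\mathfrak B}$ is therefore the expectation of a decreasing function under the law with parameter $\alpha'$. Now (b) follows from FKG and (a).

Finally, refine the set of times. Bridges that touch without crossing form a null set, so the statements pass to the limit. ∎

Non-intersecting Brownian bridges from $0$ to $0$ are the eigenvalues of a Hermitian Brownian bridge. Suppose there are $k$ of them and the time interval has length $S$. A union bound over a net of the unit sphere gives
$$
\mathbb P(\text{some path leaves }[-h,h])\le Ce^{Ck-cnh^2/S}.\tag{3.2}
$$
The same bound holds for Dyson Brownian motion started at $0$.

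**Lemma 3.2** (Barriers). *Let $J=[t_1,t_2]$ have length $S$, let $h>0$, and let $k\le cnh^2/S$. Each of the following events has probability at most $Ce^{-cnh^2/S}$.*

*(a) Under $Q$, for a given affine function $f$: $X_1\ge f$ at $t_1$ and $t_2$, $X_{k+1}\ge f$ on $J$, and $X_1<f-2h$ somewhere on $J$.*

*(b) Under $P$, for a given $i$: $X_i(t_2)\ge h$, $X_{i+k}\ge2h$ on $J$, and $X_i(t)<0.9\,h\,(t-t_1)/S$ for some $t\in[t_1+S/4,t_2]$. The same holds with time reversed.*

*Proof.* We may assume that $nh^2/S$ is large. For (a), resample the lowest $k$ paths on $J$. Lower their endpoints to $f-h$ and their ceiling to $f$, and apply (3.2).

For (b), Lemma 3.1 reduces us to $k$ Bessel bridges from $0$ to $h$, with no floor, conditioned to stay below $2h$. The conditioning event has probability at least $1/2$. To see this, raise the starting point to $h$ and the parameter to $\max(|\alpha|,\frac12)$. The resulting law is the Brownian one weighted by a factor in $[0,1]$. This factor is at least $e^{-CkS/(nh^2)}$ when all paths stay in $[h/2,3h/2]$, so (3.2) applies.

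Without the conditioning, time inversion writes the paths at time $t_1+t$ as $(t/S)\tilde X_j(S^2/t-S)$. Here $\tilde X$ is the non-colliding Bessel process started at $(h,\dots,h)$. By [KO] its drift is
$$
\frac1n\Big[\frac{\alpha+1/2}{\tilde X_j}+\sum_{l\ne j}\Big(\frac1{\tilde X_j-\tilde X_l}+\frac1{\tilde X_j+\tilde X_l}\Big)\Big].
$$
While $\tilde X_1\ge h/2$, this differs from the Dyson drift by at most $Ck/(nh)$. Drive both processes with the same noise. The Dyson drift does not increase the maximal distance between them, so up to time $3S$ this distance is at most $CkS/(nh)\le h/20$. By (3.2), $\tilde X_1\ge0.9h$ on $[0,3S]$ with the required probability. ∎

**Lemma 3.3** (Cost of a box). *Let $\mathfrak B=\{1,\dots,k\}\times(t_1,t_2)$ and $S=t_2-t_1$. If $X_1\ge h$ at $t_1$ and $t_2$, and $X_{k+1}\ge h$ on $[t_1,t_2]$, then*
$$
\rho_{\mathfrak B}\le\exp\big(Ck^2S/(nh^2)\big).
$$

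*Proof.* Let $\alpha'=\max(|\alpha|,\frac12)$. Then $Z^{\alpha'}_{\mathfrak B}\le Z_{\mathfrak B}$. Let $T^\alpha(\mathbf x,\mathbf y)$ be the partition function with constant ceiling $h$ and ordered endpoints $\mathbf x,\mathbf y\in(0,h)^k$. Lemma 3.1(b) gives
$$
\rho_{\mathfrak B}\,T^{\alpha'}(\mathbf x,\mathbf y)\le T^\alpha(\mathbf x,\mathbf y)\qquad\text{for all }\mathbf x,\mathbf y.
$$
The kernels are non-negative, so the same inequality holds for their $L^2$ operator norms.

By the Karlin–McGregor formula, $T^\alpha$ is the $k$th exterior power of the Bessel semigroup killed at $h$. Its norm is $\exp\big(-S\sum_{i\le k}j_{\alpha,i}^2/(2nh^2)\big)$, where $j_{\alpha,i}$ are the positive zeros of $J_\alpha$. Since $j_{\alpha,i}=\pi i+O(1)$, we have $\sum_{i\le k}(j_{\alpha',i}^2-j_{\alpha,i}^2)\le Ck^2$. ∎

Finally, $Q$ is a Gaussian measure conditioned on a convex set. Thus linear functionals have log-concave laws. Moreover, a functional with Lipschitz constant $\Lambda$ in the Cameron–Martin norm is sub-Gaussian about its mean on the scale $\Lambda$ [Le].

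## 4. A transport equation for the mixed resolvent

With $A,B$ as in Section 2.2, let $H_t$ be $(1-t)A+tB$ plus an independent Hermitian Brownian bridge whose entries have variance $t(1-t)/n$. This is a Hermitian Brownian motion, started from a Haar conjugate of $\operatorname{diag}(a_j)$ and conditioned to end at $B$. Its eigenvalues therefore have law $Q$. We write $Q$ also for the law of $H$.

For a complex line $\ell(t)=(1-t)p+tq$ with $|q|\le1/(2L)$, put
$$
G=(H_t-\ell(t))^{-1},\qquad\Phi=(B-q)^{-1},\qquad Y_t(\ell)=1-(1-t)\operatorname{tr}(G\Phi),
$$
$$
y(\ell)=\mathbb E\,Y_0(\ell),\qquad F(\ell)=\int_0^1\operatorname{tr}G^2\,dt .
$$
We identify a number with the corresponding constant line. If $\ell$ meets no path during $[t_1,t]$, define
$$
N_{t_1,t}(\ell)=Y_t-Y_{t_1}-\int_{t_1}^tY\operatorname{tr}G^2 .
$$
Solving this linear equation for $Y$ gives
$$
\Big|Y_t\,e^{-\int_{t_1}^t\operatorname{tr}G^2}-Y_{t_1}\Big|\le2\,e^{\int_{t_1}^t\operatorname{tr}|G|^2}\sup_{t_1\le t'\le t}|N_{t_1,t'}|.\tag{4.1}
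$$
Since $Y_1=1$, a bound on $N$ shows that $e^{-F(\ell)}$ is close to $Y_0(\ell)$.

**Lemma 4.1** (Transport). *Let $\mathcal D$ be a polydisc of such lines, in any linear coordinates, and let $\frac12\mathcal D$ be the concentric polydisc with half the radii. Let $E$ be an event on which every $\ell\in\mathcal D$ avoids the paths during $[t_1,t_2]$ and satisfies $n^{-2}\int_{t_1}^{t_2}\operatorname{tr}|G|^4\le V$. Then*
$$
Q\Big(E,\ \sup_{\ell\in\frac12\mathcal D}\ \sup_{t_1\le t\le t_2}|N_{t_1,t}(\ell)|\ge\beta\Big)\le Ce^{-c\beta^2/V}.
$$
*The same holds for a single line.*

*Proof.* Fix $\ell$. Stochastic integrals are local, so we may smooth the resolvent near its singularity and remove the smoothing at the end. We have $dH=(B-H)\,dt/(1-t)+n^{-1/2}dW$ for a standard Hermitian Brownian motion $W$, and $\operatorname{tr}(M\,dH\,M'\,dH)=\operatorname{tr}M\operatorname{tr}M'\,dt$. Itô's formula gives
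$$
dY=\mathfrak d\,dt+n^{-1/2}(1-t)\operatorname{tr}(G\Phi G\,dW),
$$
$$
\mathfrak d=\operatorname{tr}\big(G\Phi G(B-q)\big)-(1-t)\operatorname{tr}G\,\operatorname{tr}(G^2\Phi).
$$

Put $\Xi=(1-t)(G\Phi G-G^2\Phi)$. Then
$$
\operatorname{tr}(\Xi M)=0\qquad\text{whenever $M$ commutes with }H_t.\tag{4.2}
$$
Let $\mathcal I^-$ and $\mathcal I^+$ be the limits of the Riemann sums for $\int_{t_1}^t\operatorname{tr}(\Xi\,dH)$, with $\Xi$ evaluated at left and right endpoints respectively. By (4.2) with $M=H_t-q$,
$$
\mathcal I^-=\int\big[\operatorname{tr}(G\Phi G(B-q))-\operatorname{tr}G^2\big]dt+n^{-1/2}\int\operatorname{tr}(\Xi\,dW).
$$
The difference of the two integrals is a quadratic covariation:
$$
\mathcal I^+-\mathcal I^-=\int(1-t)\big[\operatorname{tr}G^2\operatorname{tr}(G\Phi)-\operatorname{tr}G\,\operatorname{tr}(G^2\Phi)\big]dt .
$$
The two $dt$-integrands add up to $\mathfrak d-Y\operatorname{tr}G^2$. Hence
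$$
N_{t_1,t}=\mathcal I^++n^{-1/2}\int_{t_1}^t(1-t')\operatorname{tr}(G^2\Phi\,dW).
$$

In its own reversed filtration, $H$ has drift $(\bar A_t-H_t)/t$, where $\bar A_t=\mathbb E[A\mid H_{t'},\,t'\ge t]$. The conditional density of $U$ is proportional to $\exp(n\operatorname{Tr}(AH_t)/t)$. So the conditional law of $A$ is invariant under conjugation by the unitaries $e^{\mathrm ixH_t}$, $x\in\mathbb R$, and $\bar A_t$ commutes with $H_t$. By (4.2) the drift does not contribute to $\mathcal I^+$, which is therefore an increment of a backward martingale.

Both martingales have quadratic variation at most $Cn^{-2}\int\operatorname{tr}|G|^4$. A continuous real local martingale $\mathcal M$ started at $0$ satisfies $\mathbb P(\sup|\mathcal M|\ge\beta,\ \langle\mathcal M\rangle\le V)\le2e^{-\beta^2/2V}$. This inequality does not require $E$ to be adapted, and it yields
$$
\mathbb E\Big[\mathbf 1_E\exp\big(c\sup_t|N_{t_1,t}(\ell)|^2/V\big)\Big]\le C.
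$$
On $E$ the exponential is plurisubharmonic in $\ell$. Its supremum over $\frac12\mathcal D$ is thus at most $16$ times its average over $\mathcal D$, and the lemma follows. ∎

From now on $\kappa>0$ is a small constant depending on $L$. We call a line *small* if $|p|,|q|\le\kappa$.

**Lemma 4.2** (The initial value). *For all $\beta>0$,*
$$
Q\Big(\sup_{\ell\text{ small}}|Y_0(\ell)-y(\ell)|\ge\beta^{4/5}\Big)\le Ce^{-cn^2\beta^2}.
$$

*Proof.* The function $\Delta=Y_0-y$ is analytic and bounded for $|p|,|q|\le1/(2L)$. Suppose first that $|\operatorname{Im}\ell|\ge c$ on $[0,1]$. Then $e^{-F(\ell)}$ has Lipschitz constant $C/n$ in the Cameron–Martin norm. By (4.1) it differs from $Y_0$ by at most $C\sup|N|$. By Lemma 4.1, $n\Delta(\ell)$ is sub-Gaussian, uniformly in such $\ell$.

Now let $|p|,|q|\le2\kappa$. Put $p(\zeta)=p+\zeta/(4L)+\bar p\zeta^2$ and define $q(\zeta)$ likewise. For $|\zeta|=1$, both are multiples of $\zeta$ by numbers in $[1/(8L),3/(8L)]$. So the first case applies on the arcs $\Gamma$ where $|\operatorname{Im}\zeta|\ge\sin(\pi/10)$. These make up $4/5$ of the circle. Subharmonicity of $\log|\Delta|$ and Jensen's inequality give
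$$
|\Delta(p,q)|^{5/4}\le C\int_\Gamma|\Delta(p(\zeta),q(\zeta))|\,|d\zeta|.
$$
Thus $n|\Delta(p,q)|^{5/4}$ is uniformly sub-Gaussian. By the sub-mean value inequality, so is its supremum over small lines. ∎

We also write $Y_t(z,q)$, where $z=\ell(t)$. The next lemma is deterministic.

**Lemma 4.3** (Approximate zeros). *Let $t\le(1+t^*)/2$ and $|q|\le\kappa$, and let $z$ lie outside the spectrum of $H_t$. Put*
$$
\vartheta=\frac1n\sum_{i:\,X_i(t)<\operatorname{Re}z+|\operatorname{Im}z|}\frac1{|X_i(t)-z|},
$$
*and suppose that $\vartheta+|Y_t(z,q)|\le c$.*

*(a) There is $q'$ with $Y_t(z,q')=0$ and $|q'-q|\le C|Y_t(z,q)|$.*

*(b) If $\operatorname{Im}z>0>\operatorname{Im}q$, then*
$$
c|\operatorname{Im}q|-C|Y_t(z,q)|\le\operatorname{Im}\operatorname{tr}G\le C|\operatorname{Im}q|+C|Y_t(z,q)|.
$$

*Proof.* The eigenvalues not counted in $\vartheta$ satisfy $\operatorname{Re}(X_i-z)^{-1}\ge|X_i-z|^{-1}/\sqrt2$. For $|q'|\le2\kappa$ and $j=1,2$ we have $(B-q')^{-j}=B^{-j}+O(\kappa)$ in norm. Hence
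$$
\operatorname{Re}\operatorname{tr}\big(G(B-q')^{-j}\big)\ge c\operatorname{tr}|G|-C\vartheta .
$$
Since $(1-t)\operatorname{tr}(G\Phi)=1-Y_t$, the case $j=1$ gives $\operatorname{tr}|G|\asymp1$. The case $j=2$ then gives $\operatorname{Re}\partial_qY_t\le-c$ and $|\partial_qY_t|\le C$ on the disc $|q'|\le2\kappa$. Part (a) follows from Rouché's theorem.

For (b), integration along a vertical segment gives $\operatorname{Im}Y_t(z,q)-\operatorname{Im}Y_t(z,\operatorname{Re}q)\asymp|\operatorname{Im}q|$. Also $-\operatorname{Im}Y_t(z,\operatorname{Re}q)\asymp\operatorname{Im}\operatorname{tr}G$, because $c\le(B-\operatorname{Re}q)^{-1}\le C$. ∎

## 5. Estimates for the Brownian paths

### 5.1 The lower boundary

Write $u=t-t^*$, and use the coordinates $(x,v)$ given by $\ell(t)=x+vu$. With the probability weights $w_{jk}=\mathbb E|U_{kj}|^2/n$ we have
$$
y(\ell)=1-\sum_{j,k}\frac{w_{jk}}{(a_j-p)(b_k-q)}=m(\lambda\sigma_n-x-\gamma v^2)+O(|x|^2+|xv|+|v|^3).\tag{5.1}
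$$
By the implicit function theorem, the zeros of $y$ near the origin are the lines $\ell_v(t)=\chi(v)+vu$. The function $\chi$ is analytic, real for real $v$, and
$$
\chi(v)=\lambda\sigma_n-\gamma v^2+O(n^{-4/3}+n^{-2/3}|v|+|v|^3).
$$
Fix a small constant $v_0$ and let $e(t)=\max_{-v_0\le v\le v_0}\ell_v(t)$. For a constant $c_0>0$ and all $t\in[0,1]$,
$$
e(t)\ge2c_0u^2-Cn^{-2/3},\qquad e(t)=\lambda\sigma_n+\frac{u^2}{4\gamma}+O(|u|^3+n^{-1}).\tag{5.2}
$$

For small $|u|$, the map $v\mapsto\ell_v(t)$ has a non-degenerate real maximum with value $e(t)$. Near that maximum, $\sqrt{e(t)-\ell_v(t)}$ is an analytic coordinate that is real for real $v$. Consequently, if $|u|,|z|\le c$ and $\operatorname{Im}z>0$, there is $v$ with $\ell_v(t)=z$ and
$$
|v|\le C(|u|+|z|^{1/2}+n^{-1/3}),\qquad-\operatorname{Im}v\asymp-\operatorname{Im}\ell_v(1)\asymp\big|\operatorname{Im}\sqrt{e(t)-z}\big|.\tag{5.3}
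$$
For $\ell_v(1)=z+(1-t)v$ we used that $\operatorname{Im}z\le2|e(t)-z|^{1/2}|\operatorname{Im}\sqrt{e(t)-z}|$. We call $\ell_v$ the *characteristic* through $(t,z)$. It satisfies $\operatorname{Im}\ell_v\ge\operatorname{Im}z$ on $[0,t]$.

### 5.2 The estimates

Let $C_0$ be a large constant, let $c_1=\min(c_0/32,1/L)$, and let $\varepsilon>0$ be small, with $4\varepsilon^2\le c_1$. The letters $d$ and $r$ denote scales in $\{1,\frac12,\frac14,\dots\}$. Put
$$
k_d=\lfloor C_0\varepsilon^3nd^3\rfloor,\qquad I_d=\{t\in[0,1]:|u|\le d\}.
$$
We use three events, which give a ceiling, a bound at the sides, and a lower bound:
$$
\begin{aligned}
\mathsf C_d&=\{X_{k_d+1}(t)\ge c_0u^2+4\varepsilon^2d^2\text{ on }I_d\},\\
\mathsf S_d&=\{X_1(t)\ge c_1d^2\text{ whenever }|u|\ge d\},\\
\mathsf L_d&=\{X_1\ge-d^2\text{ on }[0,1]\}.
\end{aligned}
$$
The event $\mathsf S_1$ is sure, and by convention so is $\mathsf L_1$. Let $\Omega_r$ be the intersection of all these events over $d\ge r$.

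**Proposition 5.1.** *For each sufficiently small $\varepsilon$ there are $K$ and a scale $d_1$ such that the following holds for $r\ge Kn^{-1/3}$.*

*(a) $Q(\Omega_r^c)\le C'e^{-cnr^3}$.*

*(b) Let $r\le d_1$, $\eta\in[r^2,8r^2]$ and $r^2\le\delta\le c'$. Outside an event of probability $C'e^{-cnr^3}+C'e^{-c'(\delta nr^3)^2}$ we have*
$$
\Big|\frac{e^{-F(\mathrm i\eta)}}{y(\mathrm i\eta)}-1\Big|\le C'\delta,\qquad\operatorname{tr}|H_{t^*}-\mathrm ir^2|^{-2}\ge\frac cr .
$$

It will matter in Section 7 that the rate $c$ does not depend on $\varepsilon$. The proof is an induction on scales, based on three lemmas.

**Lemma 5.2** (Resampling step). $Q\big((\mathsf C_d\cap\mathsf S_d)\setminus(\mathsf S_{d/2}\cap\mathsf L_{d/2})\big)\le Ce^{-cnd^3}$.

*Proof.* We apply Lemma 3.2(a) with $k=k_d$ and $h=c_1d^2/48$, which is allowed for small $\varepsilon$. Taking $f=0$ on $I_d$ gives $X_1\ge-2h$, and hence $\mathsf L_{d/2}$.

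Next let $f$ be affine, with value $-2h$ at $u=d/4$ and value $c_1d^2$ at $u=d$. Use the interval between these two times, cut off at $t=1$ if necessary; note that $b_1\ge c_1$. On this interval $f\le c_0u^2$. For $d/2\le u\le d$ we obtain $X_1\ge c_1d^2/3-4h=c_1d^2/4$. Negative $u$ is treated in the same way. ∎

**Lemma 5.3** (Large scales). *For fixed $\varepsilon$ and $d$, the probability $Q(\mathsf C_d^c)$ decays faster than any exponential in $n$, uniformly in the endpoints.*

*Proof.* Fix $\eta\in(0,1]$. Each of the following fails with probability at most $C_\eta e^{-c_\eta n^2}$:

- $|Y_0-y|\le\eta$ for all small lines;
- $|N_{0,t}(\ell)|\le\eta$ whenever $\ell$ is small and $\operatorname{Im}\ell\ge\eta$ on $[0,t]$;
- $\operatorname{tr}(H_t-H_{t'})^2\le C\eta$ whenever $|t-t'|\le\eta$.

The first statement is Lemma 4.2. The second follows from Lemma 4.1 and a finite covering. The third is a Gaussian estimate.

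If the lemma fails, we can choose a sequence of realizations in $\mathsf C_d^c$, with $n\to\infty$, on which these statements eventually hold for each $\eta=1/j$. Pass to a subsequence along which $y$, $t^*$ and $e$ converge, and the spectral measures of $H_t$ converge weakly, uniformly in $t$, to a continuous family $\mu_t$. We keep the same notation for the limits.

For real $|v|\le v_0$, let $\mu^{(v)}$ be the image of $\mu_t(dx)\,dt$ under $(t,x)\mapsto x-\ell_v(t)$. By (4.1),
$$
\exp\Big(-\int\frac{\mu^{(v)}(dx)}{(x-z)^2}\Big)=y(\ell_v+z)
$$
for small $z$ in the upper half-plane, and hence in all of it. By (5.1), the right side is analytic and positive on $(-\infty,0)$. So the imaginary part of the integral has constant boundary values there. It follows that $\mu^{(v)}$ has an affine density on $(-\infty,0)$. Since the measure is finite, this density vanishes. Therefore $\mu_t$ is supported in $[e(t),\infty)$ for every $t$.

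Put $x=\varepsilon^2d^2$. Since $\mathsf C_d$ fails, there is a time $t$ with $\mu_t((-\infty,c_0u^2+4x])\ge C_0x^{3/2}$. By (5.2), $c_0u^2\le4x$. Take the characteristic through $z=e(t)+(-2+\mathrm i)x$. By (4.1), $Y_t\to0$ on this line, and $\vartheta\to0$ by the support property. Lemma 4.3(b) gives $\operatorname{Im}\operatorname{tr}G\le C\sqrt x$ in the limit. Hence $\mu_t([e(t),e(t)+4x])\le Cx^{3/2}$. This is a contradiction if $C_0>C$. ∎

Let $\Omega_r^-=\Omega_{2r}\cap\mathsf S_r\cap\mathsf L_r$. On this event $X_{k_d+1}\ge4\varepsilon^2d^2$ on $[0,1]$ for all $d\ge2r$. So
$$
\#\{i:X_i(t)\le x\}\le C'nx^{3/2},\qquad x\ge r^2,\quad t\in[0,1].\tag{5.4}
$$
Suppose that $d\ge r$, that $|z|\le C'd^2$, and that $z$ has distance at least $c'd^2$ from the spectrum. Then (5.4) implies
$$
\operatorname{tr}|G|\le C',\qquad\operatorname{tr}|G|^2\le C'd^{-1},\qquad\operatorname{tr}|G|^4\le C'd^{-5}.\tag{5.5}
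$$
Consider a time interval of length at most $C'd$, and a polydisc of lines, on which (5.5) holds. The exponential factors in (4.1) are then at most $C'$, and Lemma 4.1 applies with $V=C'n^{-2}d^{-4}$. It gives
$$
\sup|N|\le\delta r^{5/2}d^{-3/2}\quad\text{except with probability }Ce^{-c'(\delta nr^3)^2d/r}.\tag{5.6}
$$
Also, Lemma 4.2 shows that for $\delta\ge r^2$,
$$
\sup_{\ell\text{ small}}|Y_0-y|\le\delta r^2\quad\text{except with probability }Ce^{-c(\delta nr^3)^2}.\tag{5.7}
$$

Fix a constant $C_1$ such that $|e(t)|+7r^2\le C_1r^2$ on $I_r$ for all $r\ge n^{-1/3}$.

**Lemma 5.4** (Small scales). *Let $Kn^{-1/3}\le r\le d_1$. On $\Omega_r^-$, outside an event of probability $C'e^{-c'(nr^3)^2}$, the event $\mathsf C_r$ holds and*
$$
\operatorname{Im}\operatorname{tr}(H_t-z)^{-1}\asymp\big|\operatorname{Im}\sqrt{e(t)-z}\big|\tag{5.8}
$$
*for all $t\in I_r$, $|z|\le C_1r^2$ and $\operatorname{Im}z\ge\varepsilon^3r^2$.*

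*Proof.* Let $\mathcal D=\{|x|\le C_2r^2,\ |v|\le C_2r\}$, where $C_2$ is so large that the characteristics through all these points $(t,z)$ lie in $\frac14\mathcal D$. Put $J_d=[t^*-2d,t^*-d]\cap[0,1]$. Choose a power of two $M$ such that $|\ell|\le c_1d^2/4$ on $J_d$ for all $\ell\in\mathcal D$ and $d\ge Mr$. By $\mathsf S_d$, the bounds (5.5) hold there.

Let $\delta$ be a small constant depending on $\varepsilon$. We may assume (5.7). We may also assume (5.6) on each $J_d$ with $d\ge Mr$, for all lines in $\frac12\mathcal D$.

We may further assume (5.6) with $d=r$ on $[t^*-Mr,t]$, for all $t\in I_r$ and all lines in $\frac12\mathcal D$ with imaginary part at least $\varepsilon^3r^2/2$ on that interval. Indeed, cover $\frac12\mathcal D$ by $C'$ polydiscs with radii $c'r^2$ and $c'r$. For each of them take the longest such interval among its lines. On that interval, all lines of the doubled polydisc have imaginary part at least $\varepsilon^3r^2/4$, so (5.5) holds. The total excluded probability is at most $C'e^{-c'(nr^3)^2}$.

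Fix $(t,z)$, and let $\ell$ be its characteristic, with $q=\ell(1)$. Then $|Y_0(\ell)|\le\delta r^2$. We follow this line through the intervals $J_d$ and correct it at the right end of each. There $\vartheta=0$, so by Lemma 4.3(a) we can change the slope, keeping the current position, to make $Y$ vanish.

By (4.1) and (5.6), the change of slope at the end of $J_d$ is at most $C'\delta r^{5/2}d^{-3/2}$, with an extra $C'\delta r^2$ for the first interval. The change in $x$ is $d$ times the change of slope. Summing over $d\ge Mr$, the total changes are
$$
|\Delta v|\le C'\delta r,\qquad|\Delta x|\le C'\delta r^2.
$$
Here $C'$ does not depend on $\delta$. For small $\delta$ the corrected lines therefore stay in $\frac12\mathcal D$.

The last line $\ell'$ has $Y=0$ at time $t^*-Mr$, and $\operatorname{Im}\ell'\ge\varepsilon^3r^2/2$ on $[t^*-Mr,t]$. So $|Y_t(\ell')|\le C'\delta r$. The bounds (5.5) control $\partial_zY$ and $\partial_qY$, and they give $|Y_t(z,q)|\le C'\delta r$. By (5.4), $\vartheta\le C'r$ at $(t,z)$. By (5.3), $|\operatorname{Im}q|\ge c'r$. If $\delta$ and $d_1$ are small enough, Lemma 4.3(b) now yields (5.8).

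To deduce $\mathsf C_r$, integrate (5.8) along $\operatorname{Im}z=\varepsilon^3r^2$ over $-r^2\le\operatorname{Re}z\le e(t)+5\varepsilon^2r^2$. Each eigenvalue in this interval contributes at least $\pi/(4n)$ on the left. The right side integrates to at most $C\varepsilon^3r^3$. By $\mathsf L_r$ there are no eigenvalues below $-r^2$. Finally, $e(t)\ge c_0u^2-\varepsilon^2r^2$ for large $K$. Thus $\mathsf C_r$ holds if $C_0$ is large enough, independently of $\varepsilon$. ∎

### 5.3 Proof of Proposition 5.1

Part (a) follows by adding the bounds of Lemmas 5.2, 5.3 and 5.4 over the scales $d\ge r$. Lemma 5.3 is used for the finitely many scales above $d_1$.

For (b) we may assume $\Omega_r$, and (5.8) at every scale $d\in[r,d_1]$. Taking $z=\mathrm id^2$ gives
$$
\operatorname{tr}|H_t-\mathrm id^2|^{-2}\ge c/d,\qquad t\in I_d.\tag{5.9}
$$
This contains the second claim.

Now take the constant line $\mathrm i\eta$, and cut $[0,1]$ at the times $t^*\pm d$ for $r\le d\le d_1$. At such a time $H_t>0$. The Hermitian real and imaginary parts of $G$ and $\Phi$ are then all positive, so by (5.9)
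$$
|Y_t|\ge(1-t)\operatorname{tr}(\operatorname{Im}G\,\operatorname{Re}\Phi)\ge c\,\eta\operatorname{tr}|G|^2\ge c\,\eta/d .
$$
In the same way $|Y_0|\ge c\eta$ and $|y(\mathrm i\eta)|\ge c\eta$.

Assign to each piece its distance $d$ from $t^*$, and $d=r$ to the central piece. The bounds (5.5) and (5.6) apply on each piece. For a piece $[t_1,t_2]$, (4.1) gives
$$
\Big|\frac{Y_{t_2}}{Y_{t_1}}\,e^{-\int_{t_1}^{t_2}\operatorname{tr}G^2}-1\Big|\le C'\delta\,(r/d)^{1/2}.
$$
Multiply these estimates, and use $Y_1=1$ and (5.7). ∎

## 6. The Airy limit and the renormalized energy

**Proposition 6.1.** *Assume (2.3). Under $Q$ the paths (2.4) converge in law to $\mathbf Q^\sigma$. For every fixed box in the rescaled variables, the limit (2.1) exists in probability on $\{h_{\mathfrak B}>0\}$. Jointly with the paths, $h_{\mathfrak B}$ converges, and $F_{\mathfrak B}+\log(m\lambda)$ converges to $\mathcal F_{\mathfrak B}$ on $\{h_{\mathfrak B}>0\}$.*

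*Proof.* **Step 1: one-point bounds.** Take $r$ with $K_1\le nr^3<8K_1$, where $K_1$ is large. The probability of $\Omega_r$ is then close to $1$, and on this event
$$
\xi_i(s)\ge c'(s^2+i^{2/3})-M\qquad\text{for all }i,s,\tag{6.1}
$$
with $M$ depending on $K_1$.

For an upper bound we use the second claim of Proposition 5.1(b). By (5.4), the eigenvalues above $M'r^2$ contribute at most $C'/(r\sqrt{M'})$ to that trace. Each eigenvalue contributes at most $1/(nr^4)$. So for large $M'$, at least $cnr^3/2$ eigenvalues lie below $M'r^2$. Thus each $\xi_k(0)$ is tight, with bounds depending only on $k$ and $L$.

Fix $s_0$, and let $\ell_v$ be the real line tangent to $e$ at time $t^*+\theta s_0$. The paths $X_i-\ell_v$ are non-intersecting Brownian bridges with shifted endpoints, and the shift does not change the law of $U$. Since $y(\ell_v)=0$, the new data have $\sigma_n=0$. Differentiating $y(\ell_v)=0$ in $v$ shows that their critical time is $t^*-\chi'(v)=t^*+\theta s_0$. Their constant $\gamma$ changes by $o(1)$, and their endpoints lie in $[1/(2L),2L]$.

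In the limit, this *shear* replaces $\xi_i(s)$ by
$$
\xi_i(s_0+s)-\sigma-s_0^2-2s_0s.\tag{6.2}
$$
It follows that $\xi_k(s_0)-s_0^2$ is tight, with asymptotic bounds independent of $s_0$.

**Step 2: tightness of the paths.** Let $S_k=\xi_1+\dots+\xi_k$. Each $S_k(s)$ is tight and has a log-concave law, so its mean is bounded. The mean is convex in $s$. Indeed, removing the ceiling on an interval raises the lowest $k$ paths, and their sum is then a Brownian bridge. So the means are locally Lipschitz, uniformly in $n$. The centered increments are sub-Gaussian on the scale $(2k|s-s'|)^{1/2}$. Kolmogorov's criterion gives tightness.

Next let $\Delta=\min_{[-T,T]}(\xi_{k+1}-\xi_k)$. Let $\phi$ be the trapezoid function equal to $1$ on $[-T,T]$ and to $0$ outside $[-T-1,T+1]$. For $h\in[0,1]$, subtracting $h\phi$ from the lowest $k$ paths preserves their order and increases $\Delta$ by $h$. The Cameron–Martin factor of this shift is at least some $c_M>0$ on the event $E_M$ that $|S_k|\le M$ at the four corners of $\phi$. Therefore
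$$
Q(h\le\Delta<h+\eta)\ge c_M\,Q(\Delta<\eta,\ E_M).
$$
Summing over $h=0,\eta,2\eta,\dots$ gives $Q(\Delta<\eta,\ E_M)\le\eta/c_M$.

So every subsequential limit is strictly ordered. The resampling law is continuous at strictly ordered boundary data, and hence the limit inherits the Brownian Gibbs property, as in [CH]. By Step 1 and Theorem A, it has the form
$$
s^2-\mathcal A_i(s)+\zeta_0+\zeta_1s.\tag{6.3}
$$

**Step 3: the affine shift.** Define
$$
\Theta_R(\xi)=\mathrm iR\Big[\exp\Big(2\sum_i\int\big[(\xi_i-\mathrm iR)^{-2}-(\xi_i-2\mathrm iR)^{-2}\big]ds\Big)-2\Big].
$$
By (6.1), the integrand is $O((1+s^2+i^{2/3})^{-3})$ for fixed $R$. This is summable, so $\Theta_R$ converges jointly with the paths.

For finite $n$ the exponent equals $F(\mathrm i\lambda R)-F(2\mathrm i\lambda R)$. By (5.1), $y(\mathrm i\lambda R)=m\lambda(\sigma-\mathrm iR+o(1))$. We apply Proposition 5.1(b) with $r^2\le\lambda R<4r^2$ and $\delta=R^{-5/4}$, so that $\delta nr^3\asymp R^{1/4}$. In any subsequential limit, with probability tending to $1$ as $R\to\infty$,
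$$
\Theta_R=\mathrm iR\Big[\frac{\sigma-2\mathrm iR}{\sigma-\mathrm iR}\big(1+O(R^{-5/4})\big)-2\Big].
$$
Thus $\Theta_R\to\sigma$ in probability.

For the endpoints $a_i=b_i=1+\frac12xn^{-2/3}$ we have $\sigma_n\to x$, and the limit is known to be $\mathbf Q^x$ [CH]. So $\Theta_R\to x$ under $\mathbf Q^x$, for every real $x$. The functional $\Theta_R$ is invariant under time translation, and $\mathcal A$ is stationary. Completing the square in (6.3), we conclude that $\zeta_0-\zeta_1^2/4=\sigma$ almost surely.

The same argument applies to the sheared ensemble (6.2) with $s_0=1$. It gives $\zeta_0-\sigma+\zeta_1-\zeta_1^2/4=0$. Hence $\zeta_1=0$ and $\zeta_0=\sigma$.

**Step 4: the energy.** Let $\mathcal F_{\mathfrak B,R}$ be the expression in brackets in (2.1). By (6.1), $h_{\mathfrak B}$ converges jointly with the paths, and so does $\mathcal F_{\mathfrak B,R}$ on $\{h_{\mathfrak B}>0\}$. For finite $n$,
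$$
F_{\mathfrak B}+\log(m\lambda)-\mathcal F_{\mathfrak B,R}=\operatorname{Re}F(\mathrm i\lambda R)+\log(m\lambda R).
$$
By the estimate used in Step 3, the right side tends to $0$ in probability when first $n\to\infty$ and then $R\to\infty$. So $\mathcal F_{\mathfrak B,R}$ is Cauchy in $\mathbf Q^\sigma$-probability on $\{h_{\mathfrak B}>0\}$, and the joint convergence follows. ∎

## 7. Proof of Theorems 2.1–2.3

The weight in (3.1) is unbounded. We must show that $P$ puts almost no mass where the weight is large.

### 7.1 Transfer of the estimates to the Bessel paths

Let $\mathfrak B_d$ be the box formed by the lowest $k_d$ paths over the interior of $I_d$. Define
$$
\mathsf G_d=\mathsf C_d\cap\mathsf S_d\cap\{|F_{\mathfrak B_d}+\log d^2|\le C_3\}.
$$
This event depends only on the paths outside $\mathfrak B_d$. For a suitable $C_3$, depending on $\varepsilon$, we claim that
$$
Q(\mathsf G_d^c)\le C'e^{-cnd^3},\qquad d\ge Kn^{-1/3}.\tag{7.1}
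$$

For $d>d_1$, the third condition in $\mathsf G_d$ follows from the first two. For $d\le d_1$, note that on $\Omega_d$ we have $X_i(t)\ge c'(d^2+u^2+(i/n)^{2/3})$ outside $\mathfrak B_d$. Hence
$$
|F_{\mathfrak B_d}-F(\mathrm id^2)|\le\frac{2d\,k_d}{nd^4}+\frac{C'}n\sum_i\int\frac{d^2\,du}{(d^2+u^2+(i/n)^{2/3})^3}\le C'.
$$
Since $|y(\mathrm id^2)|\asymp d^2$, Proposition 5.1 with a small constant $\delta$ gives (7.1).

It is known [Jo1, CQR] that
$$
\mathbf Q^\sigma(\inf\xi_1>0)=F_{\rm GOE}(2^{2/3}\sigma)>0.\tag{7.2}
$$
Put $z_n=(m\lambda)^{-g}D_n$. By (3.1) with the empty box, Proposition 6.1 and Fatou's lemma, $z_n$ is bounded away from $0$.

Now let $E$ be an event that depends only on the paths outside a box. Suppose that on $E$ these paths are positive, the hypotheses of Lemma 3.3 hold, and $|F_{\mathfrak B}+\log(m\lambda)|\le M$. Then (3.1) gives
$$
P(E)\le C\exp\Big(|g|M+\frac{Ck^2S}{nh^2}\Big)\,Q(E).\tag{7.3}
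$$

**Proposition 7.1.** *If $\varepsilon$ is small enough, then $P(\mathsf G_1^c)\to0$ and*
$$
P(\mathsf G_d\setminus\mathsf G_{d/2})\le C'e^{-c'nd^3},\qquad d\ge2Kn^{-1/3}.
$$

*Proof.* The event $\mathsf G_{d/2}$ involves paths inside $\mathfrak B_d$, so (7.3) does not apply at once. We uncover these paths in three steps. Let $h=\varepsilon^2d^2$, and enlarge $K$ if necessary.

*(i) The sides.* Apply Lemma 3.2(b) to the lowest $k_d$ paths on $[t^*+d/4,\min(t^*+d,1)]$, with height $c_1d^2$. On $\mathsf G_d$ the ceiling there is at least $c_0d^2/16\ge2c_1d^2$. We obtain $X_1\ge0.3\,c_1d^2$ for $u\ge d/2$. Negative $u$ is symmetric. So $P(\mathsf G_d\setminus\mathsf S_{d/2})\le Ce^{-cnd^3}$.

*(ii) One path at a time.* Write $\underline X_j=\min_{I_d}X_j$. On $\mathsf G_d$ we have $\underline X_{k_d+1}\ge h$. If $\underline X_{k_{d/2}+1}<h$, there is an index $j$ with $k_{d/2}<j\le k_d$ and $\underline X_j<h\le\underline X_{j+1}$.

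Apply Lemma 3.2(b) to the single path $X_j$ on $I_d$, with height $h/2$, in both time directions. It shows that $\underline X_j\ge h/5$, except with probability $Ce^{-c'nd^3}$. It remains to bound the probability of
$$
E_j=\mathsf G_d\cap\{h/5\le\underline X_j<h\}.
$$
This event depends only on the paths outside the box $\mathfrak B$ formed by the lowest $j-1$ paths over $I_d$. On $E_j$ we have $|F_{\mathfrak B}-F_{\mathfrak B_d}|\le C'$. So we may take $M=\frac23\log(nd^3)+C'$ in (7.3). Also $k_d^2d/(nh^2)\le C_0^2\varepsilon^2nd^3$. Finally, $E_j$ is disjoint from $\mathsf G_{d/2}$. By (7.1),
$$
P(E_j)\le C'(nd^3)^C\,e^{C\varepsilon^2nd^3}\,e^{-cnd^3}.\tag{7.4}
$$
The constants $c$ and $C$ do not depend on $\varepsilon$. We now fix $\varepsilon$ so small that $C\varepsilon^2<c/2$. Summing over the at most $nd^3$ values of $j$ gives a bound $C'e^{-c'nd^3}$.

*(iii) The remaining event.* The event
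$$
\big(\mathsf G_d\cap\mathsf S_{d/2}\cap\{\underline X_{k_{d/2}+1}\ge h\}\big)\setminus\mathsf G_{d/2}
$$
depends only on the paths outside $\mathfrak B_{d/2}$. On it, these paths are all at least $h$, and $|F_{\mathfrak B_{d/2}}-F_{\mathfrak B_d}|\le C'$. So it also satisfies (7.4). This proves the second claim.

For the first claim, note that $\mathsf G_1=\mathsf C_1$. Repeat (ii) and (iii) on $[0,1]$, with $h=4\varepsilon^2$ and $k_1<j\le n$, starting from $X_{n+1}=\infty$. The factor in (7.3) is at most $e^{C'n}$, and the events to which it is applied lie in $\mathsf C_1^c$. Lemma 5.3 completes the proof. ∎

### 7.2 Passage to the limit

The existence of (2.1) was shown in Proposition 6.1. The contribution of the box to (2.1) vanishes as $R\to\infty$, so $\mathcal F_{\mathfrak B}$ depends only on the curves outside $\mathfrak B$.

Let $\mathfrak B\subset\mathfrak B'$. The Gibbs property, together with (3.1) applied inside $\mathfrak B'$, shows that $\nu_{\mathfrak B}$ is the restriction of $\nu_{\mathfrak B'}$ to $\{h_{\mathfrak B}>0\}$. So these measures increase to a limit $\nu$, which is non-zero by (7.2). If $\alpha\ge0$, Bessel bridges do not reach the origin, and $\nu_{\mathfrak B}=\nu_\emptyset$ for every box. This gives (2.2) once we know that $\nu$ is finite.

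By a *cutoff* we mean a continuous function $\psi=\psi(h_{\mathfrak B},\mathcal F_{\mathfrak B})$, with values in $[0,1]$ and support in $[h,\infty)\times[-M,M]$, for some box $\mathfrak B$ and some $h,M>0$. For finite $n$ we replace $\mathcal F_{\mathfrak B}$ by $F_{\mathfrak B}+\log(m\lambda)$.

Let $f$ be a bounded continuous function of finitely many rescaled paths on a compact interval. Let $\bar f$ be its expectation when $\mathfrak B$ is resampled with Bessel bridges. By (3.1),
$$
z_n\,\mathbb E_P[f\psi]=\mathbb E_Q\big[\bar f\,\psi\,\rho_{\mathfrak B}\,e^{-g(F_{\mathfrak B}+\log(m\lambda))}\big].
$$
The integrand is bounded, by Lemma 3.3. Both $\bar f$ and $\rho_{\mathfrak B}$ are continuous at strictly ordered positive boundary data, because bridge laws depend continuously on their endpoints and touching without crossing has probability zero. Proposition 6.1 therefore gives
$$
z_n\,\mathbb E_P[f\psi]\longrightarrow\nu(f\psi).\tag{7.5}
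$$

Fix $\eta\in(0,1)$. Take $r$ with $K_1\le nr^3<8K_1$ and $K_1$ large. Summing Proposition 7.1 over the scales gives $\limsup P(\mathsf G_r^c)\le\eta$. In the rescaled variables, the boxes $\mathfrak B_r$ lie in one fixed box $\mathfrak B$. On $\mathsf G_r$, the quantity $h_{\mathfrak B}$ is bounded away from $0$ and $|F_{\mathfrak B}+\log(m\lambda)|$ is bounded, uniformly in $n$. So there is a cutoff $\psi$ with $\liminf\mathbb E_P\psi\ge1-\eta$.

The mass $\mathcal Z_\alpha(\sigma)$ is the supremum of $\nu(\psi')$ over all cutoffs $\psi'$. Hence (7.5) with $f=1$ gives
$$
\mathcal Z_\alpha(\sigma)\le\liminf z_n\le\limsup z_n\le\frac{\nu(\psi)}{1-\eta}\le\frac{\mathcal Z_\alpha(\sigma)}{1-\eta}.
$$
Since $\nu(\psi)<\infty$, the measure $\nu$ is finite. This proves Theorem 2.1. Letting $\eta\to0$ gives $z_n\to\mathcal Z_\alpha(\sigma)$, which is the first claim of Theorem 2.3.

The same inequalities give $\nu(\psi)\ge(1-\eta)\mathcal Z_\alpha(\sigma)$. So by (7.5),
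$$
\limsup\big|\mathbb E_Pf-\mathbf P^{\alpha,\sigma}(f)\big|\le2\eta\|f\|_\infty.
$$
This proves the convergence in Theorem 2.2.

### 7.3 Identification of the kernel and the constants

The limits depend only on $\alpha$ and $\sigma$, so we may compute them with coinciding endpoints. Take $a_i=b_i=T^{-1/2}$, where $T=1-\sigma n^{-2/3}$. Then $m_{11}=T$, $t^*=\frac12$, $m\to2$ and $\gamma\to\frac18$. Thus $\lambda\sim\frac12n^{-2/3}$, $\theta\sim\frac12n^{-1/3}$ and $\sigma_n\to\sigma$.

The paths $TX_i^2/2$ form the model of [De] with both endpoints equal to $\frac12$ and temperature $T$. Consider their positions at time $\frac12+\frac12sn^{-1/3}$, multiplied by $8n^{4/3}$. The main theorem of [De] states that, for even $n$ and up to a conjugation, the correlation kernel of these points converges to $K^{\rm tacnode}(\cdot,\cdot;\frac12(\sigma+s^2),-s,\alpha)$. The proof given there is uniform on compact subsets of $(0,\infty)$. By Section 7.2 these points converge to $\xi_i(s)^2$. This completes the proof of Theorem 2.2.

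For $\alpha=\frac12$ we have $g=0$, so the formula for $\mathcal Z_{1/2}$ is (7.2).

For $\alpha=0$ put $z=n/T$. In the confluent limit, the two determinants in $D_n$ become Hankel determinants in $z\partial_z$. With indices $0\le i,j<n$ these are
$$
\det\big[(z\partial_z)^{i+j}e^z\big]=z^{n(n-1)/2}e^{nz}\prod_{j<n}j!,\qquad\det\big[(z\partial_z)^{i+j}I_0(z)\big]=z^{n(n-1)}\det[I_{i-j}(z)];
$$
see [FW] for the second. Therefore
$$
D_n=\frac{(2\pi)^{n/2}z^{n^2/2}e^{-nz}}{\prod_{j<n}j!}\,\det[I_{i-j}(z)].
$$
By [BDJ], $e^{-z^2/4}\det[I_{i-j}(z)]\to F_{\rm GUE}(x)$ when $(n-z)/(z/2)^{1/3}\to x$. Here $x=-2^{1/3}\sigma$. We also have
$$
\prod_{j<n}j!\sim(2\pi)^{n/2}\,n^{n^2/2-1/12}\,e^{-3n^2/4+\zeta'(-1)},
$$
$$
\frac{z^2}4-nz+\frac{n^2}2\log\frac zn+\frac{3n^2}4\longrightarrow\frac{\sigma^3}6 .
$$
Hence $D_n\sim n^{1/12}e^{-\zeta'(-1)+\sigma^3/6}F_{\rm GUE}(-2^{1/3}\sigma)$. Since $g=-\frac18$, we have $(m\lambda)^g\sim n^{1/12}$. This completes the proof of Theorem 2.3. ∎
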